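\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=1.0in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[Nodal domains for generic metrics]{Lower bounds for the number of nodal domains of eigenfunctions of generic metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On any closed manifold of dimension at least two, we prove that Courant's bound for the number of nodal domains has the correct order of magnitude for a generic smooth metric with an elliptic closed geodesic. In the opposite direction, we construct an orthonormal eigenbasis on the round two-sphere in which no function has more than three nodal domains.
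\end{abstract}
\maketitle

\section{Introduction}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension $d\geq 2$. Let $\{\phi_j\}_{j\geq 1}$ be a real orthonormal basis of $L^2(M)$ with
\[
-\Delta \phi_j=\lambda_j\phi_j,\qquad 0=\lambda_1<\lambda_2\leq\lambda_3\leq\ldots,
\]
and write $N(\phi_j)$ for the number of connected components of $\{\phi_j\neq 0\}$. Courant \cite{CH53} proved that $N(\phi_j)\leq j$, and by the work of Pleijel \cite{Ple56} and B\'erard--Meyer \cite{BM82},
\begin{equation}\label{pl}
\limsup_{j\to\infty}\frac{N(\phi_j)}{j}<1.
\end{equation}
Much effort has gone into the constant in \eqref{pl}. For Dirichlet eigenfunctions of the square without singular points, Jung \cite{Jun17} obtained the value $2/\pi$ proposed by Polterovich \cite{Pol09}. He also showed that on a generic surface, counting nodal domains amounts to counting components of the nodal set.

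Behind these upper bounds is the expectation that $N(\phi_j)$ really does reach the order $j$. Nazarov and Sodin \cite{NS09} confirmed this for random spherical harmonics, and Bourgain \cite{Bou14} for certain eigenfunctions on the square torus. Both results draw on large eigenspaces. For a generic metric all eigenvalues are simple \cite{Uhl76}, so there is no freedom in choosing the eigenfunctions.

In fact even the much weaker statement
\begin{equation}\label{ho}
\limsup_{j\to\infty}N(\phi_j)=\infty
\end{equation}
is a well-known problem, raised by Hoffmann-Ostenhof \cite{HO12}. The $\limsup$ is needed, since Stern and Lewy found spherical harmonics of every degree with at most three nodal domains \cite{Lew77,BH16}. On closed manifolds, \eqref{ho} has been established in the presence of special structure, such as separation of variables or a reflection symmetry \cite{GRS13,JZ16,JJ18}. To our knowledge, it has not been proved for the generic member of any open set of smooth metrics. (For the corresponding question about critical points on surfaces, see the recent work of Gu and Yau \cite{GY26}.)

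Our goal is to prove \eqref{ho} for generic metrics, with the optimal order of growth, under a single dynamical assumption. Call a closed geodesic \emph{elliptic} if the $2d-2$ eigenvalues of its linearized Poincar\'e map are distinct and have modulus one. Let $\cE$ be the set of smooth metrics on $M$ that have an elliptic closed geodesic. This set is open, already in the $C^2$ topology. A property is \emph{generic} if it holds on a countable intersection of open dense sets.

\begin{theorem}\label{main}
Let $M$ be a closed connected manifold of dimension $d\geq 2$. For a generic metric in $\cE$, with respect to the $C^\infty$ topology, we have
\[
\limsup_{j\to\infty}\frac{N(\phi_j)}{j}>0 .
\]
\end{theorem}

In lower regularity the assumption on closed geodesics can be removed.

\begin{corollary}\label{cor}
We have $N(\phi_j)\geq j/\log j$ for infinitely many $j$ in each of the following cases:
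\begin{enumerate}
\item for a generic $C^2$ metric on the two-sphere or the two-torus;
\item for a generic $C^2$ metric on any closed surface, unless its geodesic flow is Anosov;
\item for a generic $C^1$ metric on any closed manifold of dimension $d\geq 2$.
\end{enumerate}
\end{corollary}

\begin{remark}
The conclusion of Theorem \ref{main} does not hold for every metric. On a flat torus with a generic lattice, all eigenfunctions are plane waves, and $N(\phi_j)=O(j^{1/d})$. Our method does not reach $C^\infty$-generic metrics outside the closure of $\cE$. In particular, we do not prove \eqref{ho} for generic metrics of negative curvature.
\end{remark}

Our second theorem shows that \eqref{ho} can fail for a complete eigenbasis of a surface.

\begin{theorem}\label{sphere}
The round sphere $S^2$ has a real orthonormal eigenbasis such that $N(\phi_j)\leq 3$ for all $j$.
\end{theorem}

The number $3$ is optimal, because a spherical harmonic of positive even degree has at least three nodal domains \cite{Lew77}. In dimension three, an eigenbasis with a bounded number of nodal domains was found by Jung and Zelditch \cite{JZ20} on the flat torus.

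The idea behind Theorem \ref{main} is to manufacture a substitute for a large eigenspace. An elliptic geodesic is generically surrounded by invariant tori, and each torus carries quasimodes \cite{CdV77,Laz93}. A small change of the metric gives the quasimodes of many different tori the same eigenvalue, and a suitable sum of them has a positive density of small nodal domains. As Arnold \cite{Arn72} pointed out, a quasimode need not be close to an eigenfunction. We show that every quasimode of infinite order is nevertheless close to a simple eigenfunction of a nearby metric. The details are given in Section \ref{s2}.

Superpositions of waves were used to produce nodal domains by Bourgain \cite{Bou14} and, in scattering theory, by Ingremeau \cite{Ing16}. The radial function that we use to trap a nodal domain plays the role of the barrier in \cite{NS09}.

In Section \ref{s3}, we prescribe the topology of the nodal components and prove Corollary \ref{cor}. In Section \ref{s4}, which is independent of the others, we prove Theorem \ref{sphere}.

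\section{Proof of the main theorem}\label{s2}
Throughout this section $h>0$ is small, and
\[
P_V=-h^2\Delta-1+V
\]
for a real function $V$. Functions may depend on $h$. We write $\|\cdot\|$ for the $L^2$ norm, and $O(h^\infty)$ for a function that is $O(h^k)$ in $C^k$ for every $k$.

We begin by turning quasimodes into exact solutions. No information about the spacing of the eigenvalues is needed. The choice of the set $I$ below is a device from numerical linear algebra \cite{MP12}.

\begin{lemma}\label{exact}
Let $V$ be bounded in $C^\infty$, and let $u$ be real with $\|u\|\asymp 1$ and $P_Vu=O(h^\infty)$. For every $n\geq 1$ and all sufficiently small $h$, there are real $W,v\in C^\infty(M)$ such that
\[
\|W\|_{C^n}+\|v-u\|_{C^1}\leq h^n,\qquad \ker P_{V+W}=\R v .
\]
\end{lemma}
\begin{proof}
Write $P=P_V$. After adding a constant of size $O(h^\infty)$ to $V$, we may assume that $P$ is invertible. Elliptic regularity and the Sobolev inequality give
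\begin{equation}\label{ell}
\|w\|_{C^k}\leq C_kh^{-k-d}\left(\|w\|+\|Pw\|_{C^{k+d}}\right).
\end{equation}
Let $\eta=h^{n_1}$, $r=h^{n_2}$, and $\delta=h^{n_3}$, where $n_1,n_2,n_3$ are chosen successively, each sufficiently large in terms of $n$, $d$, and the preceding ones.

Let $x_1,\ldots,x_p$ be a maximal $h^{d+2}$-separated subset of $M$, so that $p=O(h^{-d(d+2)})$. Choose $b_i\geq 0$ of integral one, supported within distance $r$ of $x_i$, with $\|b_i\|_{C^k}\leq C_kr^{-d-k}$. Put
\[
Tc=\sum_i c_ib_i\quad (c\in\R^p),\qquad T^*w=\Big(\int b_iw\Big)_{i=1}^p,
\]
and give $\R^p$ the maximum norm. We claim that
\begin{equation}\label{obs}
\|w\|\leq C\left(|T^*w|+r^{-d}\|Pw\|\right).
\end{equation}
Write $w=w_1+w_2$, where $w_1$ is the spectral projection of $w$ to $\{|P|\leq 1\}$. Then $\|w_2\|\leq\|Pw\|$ and $|T^*w_2|\leq Cr^{-d}\|Pw\|$. Also $\|w_1\|_{C^1}\leq Ch^{-1-d}\|w_1\|$, so that $\sup|w_1|\leq |T^*w_1|+Ch\|w_1\|$. This proves \eqref{obs}.

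By \eqref{obs}, the linear functional $(P\psi,T^*\psi)\mapsto\langle Pu,\psi\rangle$ has norm $O(h^\infty)$ on a subspace of $L^2\oplus\R^p$. Representing it by a vector $(w,c)$, we get $Pw+Tc=Pu$ with $\|w\|+|c|=O(h^\infty)$. Then $w=O(h^\infty)$ by \eqref{ell}. Replacing $u$ by $u-w$, we may therefore assume that
\[
u=\delta P^{-1}Tc^0,\qquad |c^0|=O(h^\infty).
\]

Consider the symmetric matrix $A=\delta\,T^*P^{-1}T$, and put $y^0=Ac^0=T^*u$. Choose $I\subset\{1,\ldots,p\}$ to maximize $|\det A_{II}|$, the empty determinant being $1$, and let $J$ be the complement of $I$. The relation $y=Ac$ is equivalent to
\[
\begin{pmatrix}-c_I\\ y_J\end{pmatrix}=A'\begin{pmatrix}y_I\\ c_J\end{pmatrix},\qquad
A'=\begin{pmatrix}-A_{II}^{-1}&A_{II}^{-1}A_{IJ}\\ A_{JI}A_{II}^{-1}&A_{JJ}-A_{JI}A_{II}^{-1}A_{IJ}\end{pmatrix}.
\]
The matrix $A'$ is symmetric. Up to sign, its principal minor with index set $K$ is the principal minor of $A$ with index set $I\triangle K$, divided by $\det A_{II}$. Indeed, both are the same ratio of Pl\"ucker coordinates of the subspace $\{y=Ac\}$. So all principal minors of $A'$ are at most $1$ in absolute value. Those of order one and two show that every entry of $A'$ is at most $\sqrt2$ in absolute value.

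Now take $c_J=0$, and for $i\in I$ take $y_i$ with $|y_i-y_i^0|\leq\eta$ and $|y_i|\geq\eta$. The resulting solution of $y=Ac$ satisfies $|c-c^0|,|y-y^0|\leq 2p\eta$. Let $v=\delta P^{-1}Tc$, so that $T^*v=y$. By \eqref{obs} and \eqref{ell},
\[
\|v-u\|_{C^1}\leq Ch^{-1-d}p\eta,\qquad \|v\|_{C^k}\leq Ch^{-k-d}\quad(1\leq k\leq n),
\]
provided that $n_3$ is large. For $i\in I$, the number $y_i$ is an average of $v$ over the support of $b_i$. Hence $|v|\geq\eta-Crh^{-1-d}\geq\eta/2$ on this support. So
\[
W=-\frac{\delta}{v}\sum_{i\in I}c_ib_i
\]
is smooth, and $(P+W)v=0$. Moreover $\|W\|_{C^n}\leq\delta(hr\eta)^{-C}$ with $C=C(n,d)$. With our choice of parameters, $\|W\|_{C^n}+\|v-u\|_{C^1}\leq h^n/2$.

It remains to make the kernel one-dimensional. Let $\chi\geq0$ be a nonzero smooth function supported in $\{v\neq0\}$. For small $t$, the function $v_t=(1+t\chi)v$ solves $(P+W_t)v_t=0$, where
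\[
W_t=W+\frac{th^2\operatorname{div}(v^2\nabla\chi)}{v^2(1+t\chi)}.
\]
If $w\in\ker(P+W)$, then $\operatorname{div}(v^2\nabla(w/v))=0$ on $\{v\neq0\}$, and so
\[
\frac{d}{dt}\Big|_{t=0}\int W_tw^2=2h^2\int\chi v^2|\nabla(w/v)|^2 .
\]
By unique continuation, this is positive unless $w\in\R v$. Thus all but one of the eigenvalues at $0$ move to first order in $t$, and $\ker(P+W_t)=\R v_t$ for small $t>0$.
\end{proof}

A small potential can be traded for a conformal factor. Put $a=(d-2)/2$.

\begin{lemma}\label{conf}
Let $n>d+2$, and let $V$ be smooth with $\|V\|_{H^n}$ smaller than a constant independent of $h\leq1$. There is a smooth $f$ with $\|f\|_{H^n}\leq C\|V\|_{H^n}$ such that $v\mapsto e^{-af}v$ maps $\ker P_V$ onto the eigenspace of the metric $e^{2f}g$ with eigenvalue $h^{-2}$.
\end{lemma}
\begin{proof}
The Laplacian of $e^{2f}g$ sends $e^{-af}v$ to $e^{-df}(e^{af}\Delta v-v\Delta e^{af})$. So we need $V=h^2e^{-af}\Delta e^{af}+1-e^{2f}$, that is,
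\[
(2-ah^2\Delta)f=-V+a^2h^2|\nabla f|^2+(1+2f-e^{2f}).
\]
The operator $(2-ah^2\Delta)^{-1}$ is bounded, uniformly in $h$, from $H^n$ to the space with norm $\|f\|_{H^n}+ah\|\nabla f\|_{H^n}$. Since $H^n$ is an algebra, the contraction principle gives a solution. It is smooth by elliptic regularity if $a>0$, and it equals $\frac12\log(1-V)$ if $a=0$.
\end{proof}

We now recall what we need from dynamics. An elliptic closed geodesic is \emph{of twist type} if its Poincar\'e map has no resonance of order at most four, and the matrix of its first Birkhoff invariants is invertible. Let $\cE_0$ be the open set of metrics having such a geodesic. By the theorem of Klingenberg and Takens \cite{KT72}, $\cE_0$ is $C^\infty$-dense in $\cE$.

By a \emph{Diophantine torus} we mean a smooth $d$-torus $\Lambda\subset S^*M$ that is invariant under the Hamiltonian flow of $|\xi|^2$, and has smooth angle coordinates $\theta\in\mathbb{T}^d=(\R/2\pi\Z)^d$ in which this flow is
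\[
\dot\theta=\omega,\qquad |\omega\cdot k|\geq c|k|^{-\tau}\quad(k\in\Z^d\setminus\{0\})
\]
for some $c,\tau>0$. Such a torus is Lagrangian, since the restriction of the symplectic form to it is exact and translation invariant. We write $\mu_\Lambda$ for its invariant probability measure, and $\pi:T^*M\to M$ for the projection.

We use the KAM theorem in the following form \cite{Pos82,Laz93}. \emph{Every neighborhood in $S^*M$ of a closed geodesic of twist type contains the image of a $C^1$ embedding $\Phi:\mathbb{T}^d\times D\to S^*M$, where $D\subset\R^{d-1}$ is a ball, such that $\Lambda_I=\Phi(\mathbb{T}^d\times\{I\})$ is a Diophantine torus for all $I$ in a compact set $D'\subset D$ of positive measure.}

\begin{lemma}\label{point}
Let $g\in\cE_0$. There exist $x_0\in M$, a function $F\in C^\infty(M)$, and a set $\Xi\subset S^*_{x_0}M$ of positive measure with the following properties. Each $\xi\in\Xi$ lies on a Diophantine torus $\Lambda(\xi)$ such that $x_0$ is a regular value of $\pi|_{\Lambda(\xi)}$. Each level set of
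\[
\rho(\xi)=\max_{\Lambda(\xi)}F\circ\pi
\]
has measure zero.
\end{lemma}
\begin{proof}
Choose $F$ without critical points on the geodesic, and choose $\Phi$ so that $d(F\circ\pi)\neq0$ on its image. The function $\tilde\rho(I)=\max_\theta F(\pi\Phi(\theta,I))$ is locally Lipschitz. Wherever it is differentiable, its gradient equals $\partial_I(F\circ\pi\circ\Phi)$ at a maximizing $\theta$. This is nonzero, because the $\theta$-derivative vanishes there. So the level sets of $\tilde\rho$ have measure zero.

Let $I\in D'$. Along each orbit in $\Lambda_I$, the critical points of $\pi|_{\Lambda_I}$ are the focal points of a Lagrangian family of Jacobi fields, and so they are isolated. Hence the critical set has measure zero in $\Lambda_I$. Together with Sard's theorem, this shows that almost every point of $\Lambda_I$ projects to a regular value.

As $I$ runs over $D'$, these points fill a set of positive measure in $S^*M$. By Fubini's theorem, this set meets some fiber $S^*_{x_0}M$ in a set $\Xi$ of positive measure. At each point of $\Xi$ the fiber is transverse to the torus, so $I$ is a local coordinate on the fiber. The last assertion follows.
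\end{proof}

The next lemma is a version of the classical construction of quasimodes \cite{CdV77,Laz93}, in which one potential enforces the quantization conditions of several tori at once.

\begin{lemma}\label{quasi}
Let $\Lambda_1,\ldots,\Lambda_K$ be Diophantine tori such that the measures $\pi_*\mu_{\Lambda_k}$ are linearly independent. For all small $h$ there are a real $V$, which is $O(h)$ in $C^\infty$, and complex functions $u_1,\ldots,u_K$, bounded in $L^2$, with $P_Vu_k=O(h^\infty)$. Near a regular value of $\pi|_{\Lambda_k}$,
\begin{equation}\label{wkb}
u_k=\sum_s a_{ks}e^{i\psi_{ks}}+O(h),\qquad \psi_{ks}=h^{-1}S_{ks}+\vartheta_{ks},
\end{equation}
and the error remains $O(h)$ after applying $h\nabla$. Here the graphs of $dS_{ks}$ are the sheets of $\Lambda_k$, the function $a_{ks}>0$ is the square root of the density of $\mu_{\Lambda_k}$ on the sheet $s$, and $\vartheta_{ks}$ is real and bounded in $C^\infty$.
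\end{lemma}
\begin{proof}
Let $\cI(\Lambda)$ be the space of finite sums of oscillatory integrals associated with $\Lambda$, with amplitudes bounded in $C^\infty$, normalized to be bounded in $L^2$. We use the following standard facts \cite{Dui74}. They are local on $\Lambda$, and require no quantization condition.
\begin{enumerate}
\item Each $u\in\cI(\Lambda)$ has a symbol $\sigma(u)$, defined modulo $O(h)$. It is a half-density on $\Lambda$ with values in a flat unitary line bundle $L_h$, whose holonomy is given by the action and the Maslov index. Every family of sections that is bounded in $C^\infty$ is a symbol, and $\sigma(u)=O(h)$ if and only if $u\in h\cI(\Lambda)$.
\item We have $\langle u,u'\rangle=\int_\Lambda\sigma(u)\overline{\sigma(u')}+O(h)$.
\item If $V=hW+O(h^2)$ with $W$ bounded in $C^\infty$, then $h^{-1}P_Vu\in\cI(\Lambda)$. Its symbol is $(-i\mathcal{L}+W)\sigma(u)$, where $\mathcal{L}$ is the Lie derivative along the flow.
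\end{enumerate}
Two further observations will be used at each step. By linear independence, we can prescribe the $K$ averages $\int W\,d\mu_{\Lambda_k}$ with $W$ in a fixed finite dimensional space of real smooth functions. By the Diophantine condition, $\omega_k\cdot\partial_\theta$ has a continuous inverse on smooth functions of mean zero on $\Lambda_k$.

On $\Lambda_k$, the bundle $L_h$ has a unit section $e_k$ with $\nabla e_k=i(\beta_k\cdot d\theta)e_k$, where $\beta_k=\beta_k(h)\in[0,1)^d$. Choose $W$ with $\int W\,d\mu_{\Lambda_k}=-\omega_k\cdot\beta_k$ for all $k$, and find real $\chi_k$ of mean zero with
\[
\omega_k\cdot\partial_\theta\chi_k+\omega_k\cdot\beta_k+W=0 .
\]
Take $V=hW$, and take $u_k$ with symbol $\sigma_k=e^{i\chi_k}e_k\,\mu_{\Lambda_k}^{1/2}$. Then $P_Vu_k\in h^2\cI(\Lambda_k)$, and \eqref{wkb} holds.

Suppose that $P_Vu_k=h^{n+1}r_k$ with $r_k\in\cI(\Lambda_k)$ and $n\geq1$. Add $h^{n+1}W'$ to $V$, and add $h^nu_k'$ to $u_k$, where $\sigma(u_k')=b_k\sigma_k$. The symbol of $r_k$ becomes
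\[
\left(-i\omega_k\cdot\partial_\theta b_k+W'+\sigma(r_k)/\sigma_k\right)\sigma_k .
\]
By (2), the mean of $\sigma(r_k)/\sigma_k$ is $h^{-n-1}\langle P_Vu_k,u_k\rangle+O(h)$, which is real up to $O(h)$. We can therefore choose a real $W'$, and then $b_k$, so that all $K$ symbols are $O(h)$. All of these choices are bounded in $C^\infty$ uniformly in $h$, and Borel summation completes the proof.
\end{proof}

We can now make an eigenfunction repeat any given pattern at a positive density of places. Let $B_R\subset\R^d$ be the closed ball of radius $R$ about the origin.

\begin{proposition}\label{pattern}
Let $g\in\cE_0$, let $H\not\equiv0$ be a real solution of $\Delta H+H=0$ on $\R^d$, and let $R,\kappa>0$. There exist $c>0$ and a coordinate chart with the following property. For every $n$ and all sufficiently small $h$, there is a smooth $f$ with $\|f\|_{C^n}=O(h)$ such that $h^{-2}$ is a simple eigenvalue of $e^{2f}g$, and a corresponding eigenfunction $\phi$ satisfies
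\[
\|\phi(x+h\,\cdot)-H\|_{C^1(B_R)}\leq4\kappa
\]
for at least $ch^{-d}$ points $x$, the balls $x+hB_R$ being disjoint.
\end{proposition}
\begin{proof}
We may assume that $\kappa$ is small. Take $x_0$, $\Xi$, and $\rho$ from Lemma \ref{point}, and use coordinates in which $g(x_0)$ is Euclidean, so that $\Xi\subset S^{d-1}$. We number the sheets of $\Lambda(\xi)$ over $x_0$ so that the first one contains $\xi$.

For some $C_0$, the set $\Xi_0$ of those $\xi\in\Xi$ for which the amplitudes in \eqref{wkb} satisfy $\sum_sa_s(x_0)\leq C_0a_1(x_0)$ has positive outer measure. After discarding a null set, every neighborhood of every point of $\Xi_0$ meets $\Xi_0$ in positive outer measure.

Suppose that a compactly supported distribution annihilates $e^{i\zeta\cdot y}$ for all $\zeta\in\Xi_0$. Its Fourier transform is analytic, so it vanishes on all of $S^{d-1}$. The distribution then annihilates each term of the expansion of $H$ in spherical harmonics, and hence $H$. By the Hahn--Banach theorem, there are $\zeta_1,\ldots,\zeta_m\in\Xi_0$ and $b_1,\ldots,b_m\in\mathbb{C}$ with
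\begin{equation}\label{approx}
\Big\|\sum_{\nu=1}^mb_\nu e^{i\zeta_\nu\cdot y}-H\Big\|_{C^1(B_R)}\leq\kappa .
\end{equation}

A single torus contributes several plane waves at $x_0$, so we isolate each $e^{i\zeta_\nu\cdot y}$ by averaging over many tori. Fix a large integer $q$ and a small $\epsilon>0$, depending only on $C_0$, $R$, $\kappa$, and the $b_\nu$. Split $\{1,\ldots,mq\}$ into groups $G_1,\ldots,G_m$ of size $q$. We choose $\xi_k\in\Xi_0$ successively, and write $\xi_{k1}=\xi_k,\xi_{k2},\ldots$ for the points of $\Lambda_k=\Lambda(\xi_k)$ over $x_0$. We require that
\begin{enumerate}
\item $|\xi_k-\zeta_\nu|<\epsilon$ for $k\in G_\nu$;
\item the numbers $\rho(\xi_k)$ are distinct;
\item $\xi_{ks}-\xi_{k1}\neq\xi_{k's'}-\xi_{k'1}$ whenever $k\neq k'$ and $s,s'\geq2$.
\end{enumerate}
At each step, (2) excludes a null set. So does (3), since $\{\xi\in S^{d-1}:\xi+w\in S^{d-1}\}$ is a null set for each $w\neq0$.

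By (2), the maximum of $F$ over the support of $\pi_*\mu_{\Lambda_k}$ is different for each $k$, so these measures are linearly independent. Take $V$ and $u_k$ from Lemma \ref{quasi}, and rescale $u_k$ so that $a_{k1}(x_0)=1$.

Let $U$ be a sufficiently small ball about $x_0$, independent of $h$. By \eqref{wkb}, for $x\in U$ and small $h$,
\begin{equation}\label{group}
\frac1q\sum_{k\in G_\nu}e^{-i\psi_{k1}(x)}u_k(x+hy)=e^{i\zeta_\nu\cdot y}+E_\nu(x,y)+O_R(\epsilon)
\end{equation}
in $C^1(B_R)$, where
\[
E_\nu(x,y)=\frac1q\sum_{k\in G_\nu}\sum_{s\geq2}a_{ks}(x_0)e^{i\xi_{ks}\cdot y}e^{i(\psi_{ks}(x)-\psi_{k1}(x))}.
\]
Expand $\|E_\nu(x,\cdot)\|^2_{H^{d+1}(B_R)}$ and average over $x\in U$. By (3), we may assume that in each term with $k\neq k'$ the function $S_{ks}-S_{k1}-S_{k's'}+S_{k'1}$ has no critical point in $\overline U$. These terms contribute $O(h)$. The others contribute at most $C_RC_0^2/q$. So if $q$ is large, the Sobolev and Chebyshev inequalities give
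\[
\sum_\nu|b_\nu|\,\|E_\nu(x,\cdot)\|_{C^1(B_R)}\leq\kappa
\]
for all $x$ in a subset of $U$ of measure at least $|U|/2$.

By the pigeonhole principle, this set has a subset $U_h$, of measure bounded below independently of $h$, on which $|e^{i\psi_{k1}(x)}-z_k|\leq\epsilon$ for all $k$, where the $z_k$ are constants of modulus one. Put
\[
u=\operatorname{Re}\sum_{\nu=1}^m\frac{b_\nu}{q}\sum_{k\in G_\nu}\overline{z_k}\,u_k .
\]
If $\epsilon$ is small, \eqref{approx} and \eqref{group} show that $\|u(x+h\,\cdot)-H\|_{C^1(B_R)}\leq3\kappa$ for $x\in U_h$. In particular $\|u\|\asymp1$. A maximal $3Rh$-separated subset of $U_h$ has at least $ch^{-d}$ points.

Finally, $P_Vu=O(h^\infty)$. Apply Lemma \ref{exact} to $u$ and then Lemma \ref{conf} to $V+W$, with a sufficiently large $n$. The function $\phi=e^{-af}v$ has the required properties.
\end{proof}

To prove Theorem \ref{main}, let $H(y)$ be the average of $e^{i\xi\cdot y}$ over $\xi\in S^{d-1}$. This is a radial function with $H(0)=1$, and it is negative on some sphere $|y|=R$. Apply Proposition \ref{pattern} with a small $\kappa$. Then $\phi$ is positive at the center of each ball $x+hB_R$ and negative on its boundary, so each of these balls contains a nodal domain. Because the eigenvalue is simple, these signs persist for all nearby metrics. Let $j$ be the index of the eigenvalue $h^{-2}$. By the min-max principle and the Weyl law for $g$, we have $j\asymp h^{-d}$, with constants depending only on $g$.

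For positive integers $k$ and $J$, let $\cO_{k,J}$ be the interior of the set of metrics for which there exists $j\geq J$ with $\lambda_j$ simple and $N(\phi_j)\geq j/k$. We have just shown that
\[
\cE_0\subset\bigcup_k\bigcap_J\overline{\cO_{k,J}} .
\]
The boundary of an open set is closed and nowhere dense. So a generic metric in $\cE$ belongs to $\cE_0$ and to none of the sets $\partial\cO_{k,J}$. Such a metric lies in $\bigcap_J\cO_{k,J}$ for some $k$, and Theorem \ref{main} follows. \qed

\section{Further development}\label{s3}
Proposition \ref{pattern} also controls the shape of the nodal set. For a closed connected hypersurface $\Sigma\subset\R^d$, let $N_\Sigma(\phi)$ be the number of components of $\{\phi=0\}$ that contain no critical point of $\phi$ and are diffeomorphic to $\Sigma$.

\begin{theorem}
For a generic metric in $\cE$, we have
\[
\limsup_{j\to\infty}\frac{N_\Sigma(\phi_j)}{j}>0
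\]
for every closed connected hypersurface $\Sigma\subset\R^d$.
\end{theorem}
\begin{proof}
By \cite{EPS13,CS19}, there is a solution $H$ of $\Delta H+H=0$ on $\R^d$ whose zero set has a component diffeomorphic to $\Sigma$ on which $\nabla H\neq0$. Such a component persists under perturbations that are $C^1$-small on a large ball. So the argument at the end of Section \ref{s2} applies with $N_\Sigma$ in place of $N$. There are only countably many diffeomorphism types, and we intersect the corresponding generic sets.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In the space of $C^k$ metrics, $k=1,2$, let $\cO_J$ be the interior of the set of metrics for which there exists $j\geq J$ with $\lambda_j$ simple and $N(\phi_j)\geq j/\log j$. A simple eigenfunction depends continuously, in the uniform norm, on the metric in the $C^1$ topology. So $\cO_J$ contains the metrics constructed in Section \ref{s2} once $h$ is small, and its closure contains $\cE$.

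Contreras and Mazzucchelli \cite{CM24} proved that on a closed surface, the smooth metrics which have an elliptic closed geodesic or an Anosov geodesic flow are $C^2$-dense. Anosov metrics form a $C^2$-open set, whose union with $\cO_J$ is therefore open and dense. This proves (2). The sphere and the torus carry no Anosov metrics \cite{Kli74}, which gives (1).

For (3), we check that $\cE$ is $C^1$-dense. Every smooth metric has a closed geodesic. Take Fermi coordinates $(t,y)$ along a short segment that the geodesic meets only once. Add $-\chi(y/\epsilon)\langle Q(t)y,y\rangle\,dt^2$ to the metric, where $\chi$ is a cutoff equal to $1$ near $0$, and $Q(t)$ is a compactly supported family of symmetric matrices. This perturbation tends to zero in $C^1$ as $\epsilon\to0$. It preserves the geodesic, and adds $Q$ to the matrix $K$ in the Jacobi equation $Y''+KY=0$.

We may thus choose $K$ freely on a short interval. Approximate delta functions produce the propagators $\left(\begin{smallmatrix}1&0\\S&1\end{smallmatrix}\right)$ with $S$ symmetric, in an arbitrarily short time. Taking $K=\omega^2$ for times $\pi/2\omega$ and $3\pi/2\omega$, with $\omega$ large, conjugates these into the matrices $\left(\begin{smallmatrix}1&S\\0&1\end{smallmatrix}\right)$. The two families generate the symplectic group. So we can realize a dense set of linearized Poincar\'e maps, and in particular an elliptic one.
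\end{proof}

\section{On the round sphere}\label{s4}
Let $\cH$ be the space of real spherical harmonics of degree $l$. Call a nonzero $u\in\cH$ \emph{good} if $N(u)\leq3$. We need an orthonormal basis of $\cH$ consisting of good functions, and we may assume that $l\geq2$.

\begin{lemma}\label{open}
The set of good functions is open in $\cH$.
\end{lemma}
\begin{proof}
By the Faber--Krahn inequality, all nodal domains of functions in $\cH$ have area at least some $c_l>0$. Choose a compact connected subset of each nodal domain of $u$, so that these sets cover the sphere up to area $c_l/2$. If $u'$ is close to $u$, it has no zero on them. Every nodal domain of $u'$ meets one of these sets, and so contains it. Hence $N(u')\leq N(u)$.
\end{proof}

Let $\theta$ be the colatitude, and let $\varphi$ be the longitude, increasing to the east. Put $P^m(\theta)=\sin^m\theta\,P_l^{(m)}(\cos\theta)$, where $P_l$ is the Legendre polynomial. We use the classical identities
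\begin{equation}\label{rec}
P^{m+1}=2m\cot\theta\,P^m-c_mP^{m-1},\qquad \partial_\theta P^m=-m\cot\theta\,P^m+c_mP^{m-1},
\end{equation}
where $c_m=(l+m)(l-m+1)$. Let $\cH_m$ be the span of $P^k\cos k\varphi$ and $P^k\sin k\varphi$ for $0\leq k\leq m$, so that $\cH_l=\cH$. We construct a good basis of $\cH_m$ by induction on $m$. In the first step we follow the signs of the function on a mesh that every nodal domain must meet, in the spirit of \cite{Jun17}.

\begin{lemma}\label{base}
The space $\cH_2$ has an orthonormal basis of good functions.
\end{lemma}
\begin{proof}
Put $L=l(l+1)$ and
\[
u=P^0+\frac{2}{\sqrt L}P^1\sin(\varphi-\alpha)+\frac{2}{\sqrt{L(L-2)}}P^2\cos2\varphi .
\]
The inner product of $u$ with its rotation by an angle $t$ about the poles is a constant times $1+2\cos t+2\cos2t$. So the rotations of $u$ by multiples of $2\pi/5$ form an orthogonal basis of $\cH_2$. It suffices to make $u$ good by a choice of $\alpha$.

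By \eqref{rec}, $u=A(\varphi)P^0+B(\theta,\varphi)P^1$ with $A=1-2\sqrt{L/(L-2)}\cos2\varphi$. The function $A$ has simple zeros on four meridians
\[
\mu_1=\pi-\varphi_0,\quad\mu_2=\pi+\varphi_0,\quad\mu_3=2\pi-\varphi_0,\quad\mu_4=2\pi+\varphi_0,
\]
where $60^\circ<2\varphi_0<66^\circ$. It is positive just west of $\mu_1$ and $\mu_3$, and negative just west of $\mu_2$ and $\mu_4$. On these meridians,
\[
B=\frac2L\left(\cot\theta+\sqrt L\sin(\varphi-\alpha)\right).
\]
Let $\theta_1<\cdots<\theta_{l-1}$ be the zeros of $P^1$ in $(0,\pi)$. Sturm comparison gives $\theta_1>\pi/(l+\frac12)$, so $|\cot\theta_i|<\sqrt L/3$. Put $k=\lceil l/2\rceil$. Define $\eta\in[0^\circ,20^\circ)$ by $\sqrt L\sin\eta=-\cot\theta_k$, and take $\alpha=\varphi_0+\eta$.

Since $\sin(2\varphi_0+\eta)>1/3$, we have $B>0$ on $\mu_1$ for $\theta\leq\theta_{l-1}$, and $B<0$ on $\mu_3$ for $\theta\geq\theta_1$. Going south, $B$ changes from positive to negative at $\theta_k$ on $\mu_2$, and at $\theta_{l-k}$ on $\mu_4$.

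Consider the mesh formed by the four meridians and the parallels $\theta=\theta_i$, which we call rows. Each cell lies in a nodal domain of a rotation of $P^1\cos\varphi$ and has smaller area, so its first Dirichlet eigenvalue exceeds $L$. Hence every nodal domain of $u$ meets the mesh.

Where a row meets a meridian, $u=0$ and $\partial_\varphi u\neq0$. So edges that have the same sign near such a vertex lie, near it, in the same nodal domain. The two horizontal edges there have opposite signs. As $u$ changes sign at most once along each vertical edge, every nodal domain contains a horizontal edge or a pole.

A horizontal edge in row $i$ has the sign of $(-1)^iA$. At its eastern end, the vertical edge leading north has the same sign if $AB<0$, and the one leading south has the same sign if $AB>0$. Here $A$ is evaluated on the horizontal edge and $B$ on the vertical one. We can therefore walk east inside a nodal domain, changing rows as follows:
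\[
\begin{array}{ll}
\text{at }\mu_1:\ i\mapsto i+1;\qquad&\text{at }\mu_2:\ i\mapsto i-1\text{ if }i\leq k,\quad i\mapsto i+1\text{ if }i\geq k;\\
\text{at }\mu_3:\ i\mapsto i-1;&\text{at }\mu_4:\ i\mapsto i-1\text{ if }i\leq l-k,\quad i\mapsto i+1\text{ if }i\geq l-k.
\end{array}
\]
A full turn starting just west of $\mu_2$ can take row $i$ to row $i-2$ if $i\leq k$, and to row $i+2$ if $i\geq k$. So from any horizontal edge we eventually reach a step that leaves the rows $1,\ldots,l-1$.

If this happens in the north, then either we reach the north pole along $\mu_2$ or $\mu_4$, or we are on the edge of row $1$ just west of $\mu_3$. If it happens in the south, then either we reach the south pole, or we are on the edge of row $l-1$ just west of $\mu_1$. Thus every nodal domain contains one of these four objects. From the edge of row $k$ just west of $\mu_2$ we can reach both a northern and a southern one. Therefore $N(u)\leq3$.
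\end{proof}

For the inductive step we resolve singular points by small perturbations, as in \cite{Lew77,EJN07}. We use the coordinate $z=\theta e^{i\varphi}$ near the north pole.

\begin{lemma}\label{pole}
Let $u,w\in\cH$ have leading terms $\im(cz^n)$ and $-\im(c\zeta z^{n-1})$ at the north pole, where $n\geq2$, and $\zeta\neq0$ lies on the bisector of one of the $2n$ nodal sectors of $\im(cz^n)$. In a small fixed disk about the pole, for small $\epsilon>0$, the nodal set of $u+\epsilon w$ is obtained from that of $u$ by detaching the two rays that bound this sector and joining them to each other. It has no singular point in the disk, except possibly the pole.
\end{lemma}
\begin{proof}
Outside a disk of radius $C\epsilon$, the $2n$ rays persist. After rescaling by $\epsilon$, the function converges smoothly to $\im\big(cz^{n-1}(z-\zeta)\big)$, and it vanishes to order exactly $n-1$ at the origin. So it suffices to examine this harmonic polynomial.

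Its only nonzero critical point is $(n-1)\zeta/n$, where it does not vanish. Its zero set has $2n$ ends and contains no closed curve. So it consists of $2n-2$ rays from the origin and one separate arc with adjacent ends. By symmetry in the bisector, this arc passes through $\zeta$, and cuts off the sector containing $\zeta$.
\end{proof}

\begin{lemma}\label{step}
For $3\leq m\leq l$, the function $Y=P^m\sin m\varphi$ is a limit of good functions in $Y+\cH_{m-1}$.
\end{lemma}
\begin{proof}
The nodal set of $Y$ consists of the columns $\varphi=\pi j/m$, $j\in\Z/2m\Z$, and of $r=l-m$ parallels. We label the latter as rows $y=1,\ldots,r$, this time from south to north. By \eqref{rec}, on these rows $\partial_\theta P^m$ has the sign of $P^{m-1}$, and $P^{m-2}=\gamma\cot\theta\,P^{m-1}$ for a constant $\gamma>0$.

Say that a crossing is resolved with type $+$ if its west arm is joined to its north arm, and with type $-$ if its west arm is joined to its south arm. Adding a small positive multiple of $w$ to a function $u$ gives type $+$ if $w\,\partial_\theta\partial_\varphi u<0$ at the crossing, and type $-$ if this product is positive.

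We first consider
\[
u_1=Y+\epsilon P^{m-1}\sin(m-1)\varphi
\]
with $\epsilon>0$ small. At a crossing in column $j$, the product above has the sign of $-\sin(\pi j/m)$. So we get type $+$ for $0<j<m$, and type $-$ for $m<j<2m$. Since $u_1$ is odd in $\varphi$, the columns $0$ and $m$ remain nodal, and the crossings on them persist.

Near the north pole, a rescaling of $u_1$ converges to $\im\big(z^{m-1}(z+1)\big)$. The zero set of this polynomial is a tree with two vertices, $0$ and $z_0=-(m-1)/m$. By oddness, the second vertex persists. Thus the columns $m-1$, $m$, and $m+1$ meet at an extra crossing, whose fourth arm leads to the pole, and all other columns run into the pole. We regard the extra crossing as lying in row $r+1$ of column $m$. Antipodally, there is an extra crossing in row $0$ of column $0$.

Next let $u_2=u_1+\epsilon'w$, where $0<\epsilon'\ll\epsilon$ and
\[
w=P^{m-2}\cos(m-2)\varphi+\kappa P^{m-1}\cos(m-1)\varphi+\tau P^{m-2}\sin(m-2)\varphi .
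\]
In rows $1,\ldots,r$, we get type $+$ in column $0$ where $\gamma\cot\theta+\kappa<0$, and in column $m$ where $\gamma\cot\theta-\kappa<0$. Put
\[
a=\max\left(0,\lceil(r-m)/2\rceil\right),\qquad b=r-a .
\]
We fix $\kappa$, before $\epsilon$, so that $\gamma\cot\theta+\kappa$ is negative on the first $a$ rows and positive on the others. At the northern extra crossing, both $w$ and $\partial_\theta\partial_\varphi u_1$ have the sign of $z_0^{m-2}$, so its type is $-$. By antipodal symmetry, the southern one has type $+$. In summary, whatever $\tau$ is, the crossing in row $y$ and column $j$ has type $+$ exactly when
\begin{equation}\label{types}
0<j<m,\quad\text{or}\quad j=0\text{ and }y\leq a,\quad\text{or}\quad j=m\text{ and }y\leq b .
\end{equation}

We claim that these resolutions produce no closed curve that avoids the poles. Use \eqref{types} to resolve all crossings of the infinite grid $\Z\times\Z/2m\Z$. This is consistent with the connections at the two extra crossings. So such a closed curve would give a closed curve in the infinite grid, contained in the rows $0,\ldots,r+1$.

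Follow one of its horizontal edges to the west. At each column, the curve moves one row south if the type is $+$ and one row north if the type is $-$, and then continues to the west. Let $f_c(y)=y-1$ for $y\leq c$, and $f_c(y)=y+1$ for $y>c$. The return map to the east side of column $m$ is $f_{a+m-1}\circ f_b$. It is increasing, so a closed curve corresponds to a fixed point $y$, which must satisfy
\[
a+m<y\leq b\qquad\text{or}\qquad b<y\leq a+m-2 .
\]
The first alternative is impossible, since $2a\geq r-m$. The second requires $2a\geq r-m+3$, and hence $a=0$. But then $y>r$, and the curve reaches row $y+1\geq r+2$. This proves the claim.

We now pass to $\R P^2$, where the two poles become one point. The function $u_1$ vanishes there to order $n=m-1\geq2$. Outside a small disk about the pole, the nodal set of $u_2$ consists of $n$ disjoint smooth arcs, which pair up the $2n$ rays of $u_1$ in a way that does not depend on $\tau$. An arc has only two ends. So of any two adjacent sectors, at least one is bounded by rays belonging to different arcs.

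Lemma \ref{pole} applies to $u_1$ and $w$, with $\zeta$ a positive multiple of $-(\tau+i)$. By the choice of $\tau$, we can select any of the $n$ sectors in the lower half-plane, and we select one bounded by different arcs. Joining these creates no closed curve. The nodal set of $u_2$ then consists of $n-1$ loops at the pole, with no other singular point.

If $n-1\geq2$, we repeat the last step by adding a much smaller multiple of $P^{n-2}\cos((n-2)\varphi-\beta)$ with a suitable $\beta$, and so on. We end with a function whose nodal set in $\R P^2$ is one simple closed curve. Its nodal set in $S^2$ consists of at most two disjoint simple closed curves, so the function is good.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sphere}]
Start with the basis of $\cH_2$ given by Lemma \ref{base}. Adjoin the normalized functions $P^m\sin m\varphi$ and $P^m\cos m\varphi$ one at a time, for $m=3,\ldots,l$. Suppose that we have a good orthonormal basis of a space $E\supset\cH_{m-1}$, and that $Y\perp E$ is the next function. By Lemma \ref{step}, or its rotation about the poles, there are good unit vectors $Y'\in E\oplus\R Y$ arbitrarily close to $Y$. Apply an orthogonal transformation of $E\oplus\R Y$, close to the identity, that takes $Y$ to $Y'$. By Lemma \ref{open}, the images of the earlier basis vectors are still good. After finitely many steps we obtain a good orthonormal basis of $\cH$.
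\end{proof}

\end{document}
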